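\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\C{\mathcal{C}}
\def\X{\mathcal{X}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\Norm{\mathcal{N}}
\def\I{\mathrm{i}}
\def\e{\varepsilon}
\def\sineb{\mathrm{Sine}_\beta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Gaussian free field fluctuations for the $\beta$-bead process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $\beta>0$ and every slope, the height function of the $\beta$-bead process converges at large scales to the Gaussian free field. This process is the stationary sequence of interlacing $\sineb$ configurations seen in the bulk of the $\beta$-corners process. Each level is a level set of the Stieltjes transform of the previous one, computed with independent Gamma weights.

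The result is universal. The Gamma law may be replaced by any law on $(0,\infty)$ with finite moments, and the limit depends on this law only through its variance. We also obtain the Dirichlet free field when the first level is any deterministic configuration with discrepancy $O(R^\gamma)$, $\gamma<1/2$, and a central limit theorem at scale $\sqrt{\log k}$ for a tagged bead after $k$ steps.

The proof combines an exact recursion for the harmonic extension of the height function, a linearization along complex characteristics, and a martingale central limit theorem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The $\beta$-bead process}
The spectra of the nested principal minors of a Hermitian matrix interlace. For the Gaussian ensembles, their joint law has an extension to every $\beta>0$, the \textit{Hermite $\beta$-corners process} \cite{GS}. In the bulk, at the scale of the spacing between eigenvalues, this array converges to a stationary sequence of interlacing infinite configurations, each distributed as the $\sineb$ process of \cite{VV}.

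For $\beta=2$ the limit is the \textit{bead process} of Boutillier \cite{Bou}, a determinantal degeneration of the honeycomb dimer model. For general $\beta$ it was constructed by Najnudel and Vir\'ag \cite{NVa} as a Markov chain. To obtain the next level, one puts independent Gamma weights on the points of the current level and takes a level set of the resulting Stieltjes transform.

An interlacing array is a random surface. For dimers, the large scale fluctuations of the surface are given by the Gaussian free field \cite{Ken}, and one expects the same for the $\beta$-bead process. When $\beta\neq2$ the determinantal formulas are lost, and to our knowledge a limit theorem was only available for the restriction of the surface to a single level. We prove convergence to the free field for all $\beta$ and all slopes. We do so for general weights, for which no explicit invariant measure is known.

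\subsection{Main results: convergence to the free field}
\subsubsection{Definitions}
We fix $\gamma\in(0,1/2)$, an angle $\theta\in(0,\pi)$, and the law of a \textit{weight} $w>0$ such that
\begin{equation}\label{weights}
\E w=1,\qquad \operatorname{Var}w=\sigma^2>0,\qquad \E w^p<\infty\ \text{ for all } p.
\end{equation}

\begin{defi}[Admissible configurations]
A configuration $\C$ is a locally finite sum of Dirac masses on $\R$. We write $\C\in\X(K)$ if
$$
\big|\C(J)-|J|\big|\le K(1+R)^\gamma\quad\text{for all $R>0$ and all intervals } J\subset[-R,R],
$$
and we let $\X:=\bigcup_K\X(K)$. A \textit{counting function} of $\C$ is a right-continuous function $N:\R\to\Z$ with $dN=\C$.
\end{defi}

\begin{defi}[The bead chain]\label{def:chain}
Given $\C\in\X$, attach independent copies $w_\lambda$ of $w$ to its points, counted with multiplicity, and let
$$
F(z):=\pi\cot\theta+\lim_{R\to\infty}\sum_{\lambda\in\C,\ |\lambda|\le R}\frac{w_\lambda}{\lambda-z}.
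$$
Almost surely $F$ is meromorphic, and it increases from $-\infty$ to $+\infty$ between two consecutive points of $\C$ (see Section \ref{sec:recursion}). The next level $\C'$ is the configuration whose counting function is the right-continuous version of
\begin{equation}\label{step}
N':=N-\mathbf 1_{\{F<0\}}.
\end{equation}
Iterating with independent weights gives the \textit{bead chain} $(\C_k)$, with counting functions $(N_k)$ that are determined up to one additive constant.
\end{defi}

If $\C$ has no multiple point, then $\C'$ is the zero set of $F$. One step maps $\X(K)$ into $\X(K+1)$. By a \textit{stationary bead chain} we mean a stationary chain $(\C_k)_{k\in\Z}$ with values in $\X$.

We normalize $\sineb$ to have intensity $1$, and we use two results of Najnudel and Vir\'ag.
\begin{itemize}
\item[(a)] If $\beta w/2$ has the Gamma law of parameter $\beta/2$, so that $\sigma^2=2/\beta$, then the law of $\sineb$ is invariant under the step $\C\mapsto\C'$, for every $\theta$ \cite{NVa}. The corresponding stationary chain is the \textit{$\beta$-bead process}, and $\theta$ parametrizes its slope.
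\item[(b)] Under $\sineb$, $\operatorname{Var}\C(J)\le C_\beta\log(2+|J|)$ for every interval $J$ \cite{NVb}.
\end{itemize}

\begin{prop}[Stationary chains]\label{prop:existence}
For $\gamma>1/3$, the $\beta$-bead process takes values in $\X$. For every $\gamma$, every $\theta$ and every weight law satisfying \eqref{weights}, there exists a stationary bead chain, and its levels have no multiple points.
\end{prop}

\begin{defi}[Height function and complex structure]
We let
$$
H_k(x):=N_k(x)-x+\frac{k\theta}{\pi},\qquad
\tau:=-\frac{\sin\theta}{\pi}\,e^{-\I\theta},\qquad \Omega(x,t):=x+t\tau .
$$
We denote by $h_k$ the Poisson extension of $H_k$ to the upper half-plane. Note that
\begin{equation}\label{eta}
\eta:=\Im\tau=\frac{\sin^2\theta}{\pi}=\pi|\tau|^2>0,\qquad |H_{k+1}-H_k|\le1 .
\end{equation}
\end{defi}

\begin{defi}[Test measures]
A test measure is a signed measure $\mu=f(x,t)\,dx\,\nu(dt)$ on $\R^2$, where $\nu$ is a finite measure and $f$ is measurable, compactly supported and $C^2$ in $x$, with $f,\partial_xf,\partial_x^2f$ bounded.
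\end{defi}

Test measures form a vector space. It contains the smooth densities on $\R^2$ and the smooth densities on horizontal lines.

\subsubsection{Statement of the results}
\begin{theo}[Free field limit for the bead process]\label{theo:stationary}
Consider the $\beta$-bead process, with $\sigma^2=2/\beta$, or more generally any stationary bead chain. For every test measure $\mu$ of total mass zero, as $\ell\to\infty$,
$$
\int H_{\lfloor\ell t\rfloor}(\ell x)\,\mu(dx,dt)\ \Longrightarrow\
\Norm\Big(0,\ \frac{\sigma^2}{2\pi^2}\iint-\log|\Omega(P)-\Omega(P')|\,\mu(dP)\mu(dP')\Big).
$$
\end{theo}

By linearity, the convergence is joint over finitely many test measures. The limit is the full-plane Gaussian free field in the coordinate $\Omega$.

\begin{theo}[Dirichlet free field from a deterministic level]\label{theo:dirichlet}
Start the bead chain from any $\C_0\in\X$, and let $Y_k(x):=H_k(x)-h_0(x+k\tau)$ for $k\ge1$. For every test measure $\mu$ supported in $\{t>0\}$, as $\ell\to\infty$,
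$$
\int Y_{\lfloor\ell t\rfloor}(\ell x)\,\mu(dx,dt)\ \Longrightarrow\
\Norm\Big(0,\ \frac{\sigma^2}{2\pi^2}\iint\log\Big|\frac{\Omega(P)-\overline{\Omega(P')}}{\Omega(P)-\Omega(P')}\Big|\,\mu(dP)\mu(dP')\Big).
$$
\end{theo}

\begin{theo}[Pointwise heights and the tagged bead]\label{theo:points}
Consider a stationary bead chain. Let $(x_\alpha,k_\alpha)$, $1\le\alpha\le n$, be points of $\R\times\Z$ depending on $\ell$, of size $O(\ell)$, and assume that
$$
\frac{\log\big(2+|\Omega(x_\alpha,k_\alpha)-\Omega(x_{\alpha'},k_{\alpha'})|\big)}{\log\ell}\longrightarrow a_{\alpha\alpha'} .
$$
Then, for real numbers $c_\alpha$ with $\sum c_\alpha=0$,
$$
\frac1{\sqrt{\log\ell}}\sum_\alpha c_\alpha H_{k_\alpha}(x_\alpha)\ \Longrightarrow\
\Norm\Big(0,\ -\frac{\sigma^2}{2\pi^2}\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}a_{\alpha\alpha'}\Big).
$$
Moreover, the tagged bead $\lambda_k:=\inf\{x: N_k(x)\ge N_0(0)\}$ satisfies, as $k\to\infty$,
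$$
\frac{\lambda_k-k\theta/\pi}{\sqrt{\log k}}\ \Longrightarrow\ \Norm\Big(0,\frac{\sigma^2}{\pi^2}\Big).
$$
\end{theo}

\begin{remark}
For non-Gamma weights we do not claim that the stationary chain is unique. Theorems \ref{theo:stationary} and \ref{theo:points} apply to each stationary chain. We have not tried to weaken the moment assumption in \eqref{weights}.
\end{remark}

\subsubsection{Notation}
We write $A\lesssim B$, or $A=O(B)$, if $|A|\le CB$. The constant $C$ may depend on $\theta$, $\gamma$, the weight law and the exponents $b,p$ introduced below, and in Section \ref{sec:final} also on $K$ and on the test data. It never depends on the level. We denote by $B(\zeta,r)$ the open disc of center $\zeta$ and radius $r$, and by $\|\cdot\|_p$ the $L^p(\P)$ norm. For a chain started at level $0$, $\F_k$ is the $\sigma$-algebra generated by the weights used to build $\C_1,\dots,\C_k$.

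\subsection{Strategy of the proof and connection with other works}
\subsubsection{Strategy of proof}
There are three steps.
\begin{enumerate}
\item Let $\Phi_k$ be holomorphic with $\Im\Phi_k=\pi h_k$. The step \eqref{step} is equivalent to the exact recursion $\Phi_{k+1}=\Phi_k-\log(1-\tau(\Phi_k'+\xi_k))$, where the noise $\xi_k$ is conditionally centered.
\item To first order this reads $\Phi_{k+1}(z)\approx\Phi_k(z+\tau)+\tau\xi_k(z+\tau)$. An observable is thus transported from one level to the previous one, and moves away from the real axis in the process. At height $y$ we propagate the bound $|\Phi_k'|\le y^{-b}$ with $b>1/2$, which makes the nonlinear terms summable along the trajectory. This is where a discrepancy smaller than $\sqrt R$ is needed.
\item What remains is a martingale. Up to negligible terms, its bracket is a Riemann sum for the Green function of the half-plane.
\end{enumerate}

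\subsubsection{Connections with other works}
On a single level of the $\beta$-bead process, Theorem \ref{theo:stationary} is the central limit theorem for linear statistics of $\sineb$ due to Lebl\'e \cite{Leb}, see also \cite{Lam}. On a single level and with two points, Theorem \ref{theo:points} is the central limit theorem for the number of points of \cite{KVV}. Our proofs do not use these results.

For finite arrays observed at the macroscopic scale, convergence to the free field is known for Wigner minors \cite{Bor}, for $\beta$-Jacobi corners \cite{BG}, and for general $\beta$-corners processes through the dynamical loop equations of Gorin and Huang \cite{GH}. The last work is the closest to ours. Its loop equations rest on the explicit form of the transition probabilities, and the scale of observation is that of the whole array. In the present paper the size of the array is sent to infinity first and the weights are arbitrary.

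At the edge of the spectrum, the free field limit has recently been proved for the Airy line ensemble \cite{DFZ} and for its $\beta$-analogue \cite{GZ}. For the infinite Dyson Brownian motion at $\beta=2$, a logarithmic central limit theorem for a tagged particle is obtained in \cite{OS}.

Two of our tools are borrowed. The recursion in Step 1 is the exponential representation of a Herglotz function, which is the Markov--Krein correspondence in Kerov's theory of interlacing sequences \cite{Ker}. Propagating bounds on a Stieltjes transform along characteristics was used by Huang and Landon \cite{HL} for Dyson Brownian motion.

\subsubsection{Plan of the paper}
\begin{itemize}
\item In Section \ref{sec:recursion} we derive the recursion and estimate the noise.
\item In Section \ref{sec:linear} we linearize the recursion along a characteristic.
\item In Section \ref{sec:martingale} we prove a central limit theorem for the harmonic extensions.
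\item In Section \ref{sec:final} we return to the real line and prove the three theorems.
\item Section \ref{sec:aux} contains the proofs of Lemma \ref{lem:apriori} and Proposition \ref{prop:existence}.
\end{itemize}

\subsection{A priori bounds in terms of the discrepancy}
Let $\C\in\X(K)$, let $H(x)=N(x)-x+\mathrm{const}$, and let $h$ be the Poisson extension of $H$. For $\Im z>0$ we define the centered Stieltjes transform
$$
m(z):=\lim_{R\to\infty}\sum_{\lambda\in\C,\ |\lambda|\le R}\frac1{\lambda-z}-\I\pi .
$$

\begin{lem}[A priori bounds]\label{lem:apriori}
The limit exists, and every holomorphic $\Phi$ with $\Im\Phi=\pi h$ satisfies $\Phi'=m$. In particular $|\nabla h|=|m|/\pi$. For $z=x+\I y$ with $y>0$, we have
\begin{gather}
|h(z)-H(0)|+y|m(z)|\lesssim K(1+|z|)^\gamma,\label{discrepancy}\\
\sum_{\lambda\in\C}|\lambda-z|^{-2}=\frac{\pi+\Im m(z)}{y},\label{ward}\\
|H(x)-h(z)|\lesssim y\,(1+|m(z)|).\label{boundary}
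\end{gather}
\end{lem}

\section{The one-step recursion}\label{sec:recursion}
\subsection{The exact identity}
We write $F_k$ and $m_k$ for the functions associated with $\C_k$.

\begin{defi}[The noise]
We let
$$
\xi_k(z):=\sum_{\lambda\in\C_k}\frac{w_\lambda-1}{\lambda-z}.
$$
\end{defi}

Given $\C_k$, the series at $z=\I$ has independent centered terms with summable variances, so it converges almost surely. Its difference with the series at $z$ converges absolutely, locally uniformly outside $\C_k$. Together with Lemma \ref{lem:apriori}, this shows that $F_k$ is meromorphic, with $\Im F_k>0$ in the upper half-plane and $F_k'>0$ on $\R\setminus\C_k$. This justifies Definition \ref{def:chain}.

Since $-\tau(\pi\cot\theta+\I\pi)=1$, we have in the upper half-plane
\begin{equation}\label{Fk}
-\tau F_k=1-\tau(m_k+\xi_k).
\end{equation}

\begin{lem}[The recursion]\label{lem:recursion}
There are holomorphic functions $\Phi_k$ on the upper half-plane such that $\Im\Phi_k=\pi h_k$, $\Phi_k'=m_k$, and
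\begin{equation}\label{recursion}
\Phi_{k+1}=\Phi_k-\log\big(1-\tau(m_k+\xi_k)\big),
\end{equation}
with the principal branch of the logarithm.
\end{lem}
\begin{proof}
The function $\arg F_k$ is harmonic with values in $(0,\pi)$, and its boundary values are $\pi\mathbf 1_{\{F_k<0\}}$. It is therefore the Poisson extension of this function, and \eqref{step} gives
$$
\pi(h_{k+1}-h_k)=\theta-\arg F_k=-\arg(-\tau F_k),
$$
with $\arg(-\tau F_k)\in(-\theta,\pi-\theta)$. We choose $\Phi_0$ with $\Im\Phi_0=\pi h_0$ and define $\Phi_k$ by \eqref{recursion}. By \eqref{Fk} we get $\Im\Phi_k=\pi h_k$ for all $k$, and then $\Phi_k'=m_k$ by Lemma \ref{lem:apriori}.
\end{proof}

\subsection{Moments of the noise}
We have $\E[\xi_k(z)|\F_k]=0$. By partial fractions,
\begin{align}
\E\big[\xi_k(z)\overline{\xi_k(z')}\,\big|\,\F_k\big]&=\sigma^2\,\frac{2\pi\I+m_k(z)-\overline{m_k(z')}}{z-\overline{z'}},\label{cov1}\\
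\E\big[\xi_k(z)\xi_k(z')\,\big|\,\F_k\big]&=\sigma^2\,\frac{m_k(z)-m_k(z')}{z-z'},\label{cov2}
\end{align}
where the last expression equals $\sigma^2m_k'(z)$ for $z=z'$.

\begin{defi}[Regular points]
Let $b\in(1/2,1)$. For $\Im\zeta\ge1$, we let $\chi_k(\zeta)$ be the indicator of the $\F_k$-measurable event
$$
\big\{|m_k|\le(\Im\zeta)^{-b}\ \text{ on }B(\zeta,\tfrac12\Im\zeta)\big\}.
$$
\end{defi}

\begin{lem}[Bounds near a regular point]\label{lem:noise}
Let $y=\Im\zeta\ge1$, $z\in B(\zeta,7y/8)$ and $p\ge2$. For $n=0,1$,
\begin{equation}\label{noise}
\chi_k(\zeta)\,|m_k^{(n+1)}(z)|\lesssim y^{-1-n},\qquad
\|\chi_k(\zeta)\,\xi_k^{(n)}(z)\|_p\lesssim y^{-1/2-n}.
\end{equation}
\end{lem}
\begin{proof}
For real $\lambda$ we have $|\lambda-z|\ge|\lambda-\zeta|/8\ge y/8$. When $\chi_k(\zeta)=1$, identity \eqref{ward} at $\zeta$ thus gives $\sum_\lambda|\lambda-z|^{-q}\lesssim y^{1-q}$ for $q=2,3,4$. This proves the first bound.

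For the second we use Burkholder's and Minkowski's inequalities, which give, for martingale differences $D_j$,
\begin{equation}\label{burkholder}
\Big\|\sum_jD_j\Big\|_p^2\lesssim\sum_j\|D_j\|_p^2 .
\end{equation}
We apply this conditionally on $\F_k$ to the series defining $\xi_k^{(n)}(z)$.
\end{proof}

\section{Linearization along a characteristic}\label{sec:linear}
\subsection{The main estimate}
Let $\C_0\in\X$ be deterministic. We fix a level $k\ge0$ and a point $z=x+\I y$, and we define, for $0\le j\le k$,
$$
\zeta_j:=z+(k-j)\tau,\qquad y_j:=\Im\zeta_j=y+(k-j)\eta,\qquad B_j:=B(\zeta_j,y_j/2).
$$
We abbreviate $\chi_j:=\chi_j(\zeta_j)$, and we let $\e:=\frac1{10}\min(b-\frac12,1-b)$.

\begin{prop}[Linearization]\label{prop:linear}
There is $y_*$, depending only on $\theta$, $b$ and the weight law, such that the following holds. Assume that $y\ge y_*$ and that
\begin{equation}\label{initial}
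\sup_{B_0}|m_0|\le\tfrac12\,y_0^{-b}.
\end{equation}
Then there is an event $\G(z,k)$, with $\P(\G(z,k)^c)\lesssim y^{-p}$ for every $p$, on which $\chi_j=1$ for all $0\le j\le k$, and
\begin{equation}\label{linear}
\Phi_k(z)=\Phi_0(z+k\tau)+\tau\sum_{j<k}\xi_j(\zeta_j)+O(y^{-\e}).
\end{equation}
The constants do not depend on $k$, $z$ or $\C_0$.
\end{prop}

The rest of this section is the proof. We will often use that, for $q>1$,
\begin{equation}\label{sums}
\sum_{i\le j}y_i^{-q}\lesssim y_j^{1-q}.
\end{equation}

\subsection{A good event}
For $u\in B(\zeta_j,7y_j/8)$ and $i<j$, the point $u+(j-i)\tau$ lies in $B(\zeta_i,7y_i/8)$. We let
$$
T_j(u):=\sum_{i<j}\chi_i\,\xi_i'\big(u+(j-i)\tau\big),\qquad
Q:=\sum_{i<k}\chi_i\big(\xi_i(\zeta_i)^2-\sigma^2m_i'(\zeta_i)\big).
$$
Both are sums of martingale differences, the second by \eqref{cov2}. By \eqref{noise}, \eqref{burkholder} and \eqref{sums},
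$$
\|T_j(u)\|_p\lesssim\Big(\sum_{i<j}y_i^{-3}\Big)^{1/2}\lesssim y_j^{-1},\qquad
\|Q\|_p\lesssim\Big(\sum_{i<k}y_i^{-2}\Big)^{1/2}\lesssim y^{-1/2}.
$$
The functions $T_j$ and $\chi_j\xi_j$ are holomorphic. By Cauchy's formula on the circle of center $\zeta_j$ and radius $4y_j/5$, their suprema over $B(\zeta_j,3y_j/4)$ have $L^p$ norms $O(y_j^{-1})$ and $O(y_j^{-1/2})$ respectively.

We let $\G(z,k)$ be the event that $|Q|\le y^{-1/4}$ and that, for all $0\le j\le k$,
\begin{equation}\label{good}
\sup_{B(\zeta_j,3y_j/4)}\chi_j|\xi_j|\le y_j^{-1/2+\e},\qquad \sup_{B_j}|T_j|\le y_j^{-1+\e}.
\end{equation}
By Markov's inequality and \eqref{sums}, the complement has probability $O(y^{1-p\e})$ for all large $p$. This is the announced bound.

We now work on $\G(z,k)$, and everything that follows is deterministic. If $\chi_i=1$, Cauchy's estimates and \eqref{good} give
\begin{equation}\label{xibounds}
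|\xi_i^{(n)}|\lesssim y_i^{-1/2-n+\e}\quad\text{on }B(\zeta_i,2y_i/3),\qquad n=0,1,2.
\end{equation}

\subsection{Propagation of regularity}
We prove by induction that $\chi_j=1$. For $j=0$ this follows from \eqref{initial}.

Assume that $\chi_i=1$ for all $i<j$. Let $u\in B_j$ and set $u_i:=u+(j-i)\tau$ for $i\le j$. For $i<j$, the point $u_i$ lies in $B_i$, at distance at least $(j-i)\eta/2$ from its boundary. Hence
$$
|m_i(u_i)|\le y_i^{-b},\qquad |m_i'(u_i)|\lesssim\frac{y_i^{-b}}{j-i}.
$$
If $y_*$ is large, the segment from $u_i$ to $u_{i+1}=u_i-\tau$ lies in $B(\zeta_i,2y_i/3)$. By \eqref{noise}, \eqref{xibounds} and $b>1/2$, we obtain
$$
(|m_i|+|\xi_i|)(u_{i+1})\lesssim y_i^{-1/2+\e},\qquad
(|m_i'|+|\xi_i'|)(u_{i+1})\lesssim\frac{y_i^{-b}}{j-i}+y_i^{-3/2+\e}.
$$
Differentiating \eqref{recursion} gives
$$
m_{i+1}=m_i+\frac{\tau(m_i'+\xi_i')}{1-\tau(m_i+\xi_i)},
$$
which we evaluate at $u_{i+1}$. By Taylor's formula,
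$$
(m_i+\tau m_i')(u_{i+1})=m_i(u_i)+O(y_i^{-2}),\qquad \xi_i'(u_{i+1})=\xi_i'(u_i)+O(y_i^{-5/2+\e}).
$$
Therefore
$$
m_{i+1}(u_{i+1})=m_i(u_i)+\tau\xi_i'(u_i)+O\Big(y_i^{-2+2\e}+\frac{y_i^{-b-1/2+\e}}{j-i}\Big).
$$
We sum over $i<j$. The first error contributes $O(y_j^{-1+2\e})$. The second contributes $O(y_j^{-b-1/2+\e}\log y_j)$, which is $O(y_j^{-1})$. Thus
$$
m_j(u)=m_0(u_0)+\tau T_j(u)+O(y_j^{-1+2\e}).
$$
By \eqref{initial}, \eqref{good} and $y_0\ge y_j$, we get
$$
|m_j(u)|\le\tfrac12y_j^{-b}+O(y_j^{-1+2\e}).
$$
Since $1-2\e>b$, the right-hand side is at most $y_j^{-b}$ if $y_*$ is large. Hence $\chi_j=1$.

\subsection{Expansion of the recursion}
For $j<k$, the segment from $\zeta_j$ to $\zeta_{j+1}=\zeta_j-\tau$ lies in $B(\zeta_j,y_j/4)$. On this disc $|m_j|\le y_j^{-b}$ and, by Cauchy's estimate, $|m_j'|\lesssim y_j^{-1-b}$. Expanding the logarithm in \eqref{recursion} and using \eqref{xibounds}, we find
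$$
\Phi_{j+1}(\zeta_{j+1})=\Big(\Phi_j+\tau m_j+\tau\xi_j+\frac{\tau^2}2\xi_j^2\Big)(\zeta_{j+1})+O\big(y_j^{-b-1/2+\e}+y_j^{-3/2+3\e}\big).
$$
We have $(\Phi_j+\tau m_j)(\zeta_{j+1})=\Phi_j(\zeta_j)+O(y_j^{-1-b})$. Moving the argument of $\xi_j$ from $\zeta_{j+1}$ to $\zeta_j$ costs $O(y_j^{-3/2+\e})$. Subtracting $\sigma^2m_j'(\zeta_j)$ from $\xi_j(\zeta_j)^2$ costs $O(y_j^{-1-b})$. Summing over $j<k$ with \eqref{sums} gives
$$
\Phi_k(z)=\Phi_0(\zeta_0)+\tau\sum_{j<k}\xi_j(\zeta_j)+\frac{\tau^2}2Q+O\big(y^{1/2-b+\e}+y^{-1/2+3\e}\big).
$$
By the choice of $\e$ and the bound $|Q|\le y^{-1/4}$, this implies \eqref{linear}. The proof of Proposition \ref{prop:linear} is complete.\qed

\section{The martingale term}\label{sec:martingale}
In this section and the next, we fix $b\in(1/2,1-\gamma)$. For $\Im z>0$ and $k\ge0$ we let
$$
Y(z,k):=h_k(z)-h_0(z+k\tau).
$$

\begin{defi}[The regularized Green function]
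For $z=x+\I y$, $z'=x'+\I y'$ and $k\ge k'$, write $\Omega=\Omega(x,k)$ and $\Omega'=\Omega(x',k')$, and let
\begin{equation}\label{green}
G(z,k;z',k'):=\frac{\sigma^2}{2\pi^2}\log\Big|\frac{\Omega-\overline{\Omega'}+\I(y+y')}{\Omega-\Omega'+\I(y+y')}\Big| .
\end{equation}
We extend $G$ to $k<k'$ by symmetry.
\end{defi}

\begin{prop}[CLT in the upper half-plane]\label{prop:clt}
Fix $K$ and $A$. For each $\ell$, let $\C_0\in\X(K)$, and let $(z_\alpha,k_\alpha,c_\alpha)$ be a finite family, with $z_\alpha=x_\alpha+\I y_\alpha$ and $c_\alpha\in\R$. Assume that
$$
|x_\alpha|\le A(y_\alpha+k_\alpha),\qquad \sum_\alpha|c_\alpha|\le A,\qquad \sum_\alpha y_\alpha^{-p}\to0\ \text{ for some } p>0,
$$
and that
$$
V_\ell:=\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}G(z_\alpha,k_\alpha;z_{\alpha'},k_{\alpha'})\longrightarrow V .
$$
Then $\sum_\alpha c_\alpha Y(z_\alpha,k_\alpha)\Longrightarrow\Norm(0,V)$. Moreover, with probability tending to $1$, $|m_{k_\alpha}(z_\alpha)|\le1$ for all $\alpha$.
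\end{prop}

The initial configuration may depend on $\ell$, so the convergence is uniform over $\C_0\in\X(K)$.

\begin{proof}
\textbf{Reduction to a martingale.} Let $\underline y:=\min_\alpha y_\alpha$, which tends to infinity. Consider the characteristic of $(z_\alpha,k_\alpha)$, and let $y_0=y_\alpha+k_\alpha\eta$ be its height at level $0$. On the disc $B_0$ we have $|z|\le C_Ay_0$, so \eqref{discrepancy} gives $|m_0|\le C_{A,K}\,y_0^{\gamma-1}$ there. Since $b<1-\gamma$, assumption \eqref{initial} holds for large $\ell$.

By Proposition \ref{prop:linear}, the event $\G:=\bigcap_\alpha\G(z_\alpha,k_\alpha)$ has probability tending to $1$. This proves the last claim. Let $\zeta_j^\alpha:=z_\alpha+(k_\alpha-j)\tau$, and
$$
D_j^\alpha:=\frac1\pi\mathbf 1_{\{j<k_\alpha\}}\,\chi_j(\zeta_j^\alpha)\,\Im\big(\tau\xi_j(\zeta_j^\alpha)\big),\qquad D_j:=\sum_\alpha c_\alpha D_j^\alpha .
$$
Then $D_j$ is $\F_{j+1}$-measurable and $\E[D_j|\F_j]=0$. Taking imaginary parts in \eqref{linear}, we get on $\G$
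$$
\sum_\alpha c_\alpha Y(z_\alpha,k_\alpha)=\sum_jD_j+O(A\underline y^{-\e}).
$$

\textbf{The Lyapunov condition.} By Jensen's inequality, \eqref{noise} and \eqref{sums},
$$
\sum_j\E D_j^4\le A^3\sum_\alpha|c_\alpha|\sum_j\E(D_j^\alpha)^4\lesssim A^4/\underline y\longrightarrow0 .
$$

\textbf{The bracket.} Let $j<k_{\alpha'}\le k_\alpha$, and write $\zeta=\zeta_j^\alpha$ and $\zeta'=\zeta_j^{\alpha'}$. We use the identity $\Im U\,\Im U'=\frac12\Re(U\overline{U'}-UU')$ together with \eqref{cov1} and \eqref{cov2}. On $\G$ this gives
$$
\E[D_j^\alpha D_j^{\alpha'}|\F_j]=\frac{\sigma^2}{2\pi^2}\Re\Big(|\tau|^2\,\frac{2\pi\I+m_j(\zeta)-\overline{m_j(\zeta')}}{\zeta-\overline{\zeta'}}-\tau^2\,\frac{m_j(\zeta)-m_j(\zeta')}{\zeta-\zeta'}\Big).
$$
Let $r:=\min(\Im\zeta,\Im\zeta')$. We claim that all the terms involving $m_j$ are $O(r^{-1-b})$. Indeed, $|m_j|\le r^{-b}$ at both points and $|\zeta-\overline{\zeta'}|\ge r$. For the last quotient, the claim is immediate if $|\zeta-\zeta'|\ge r/4$, and otherwise it follows from Cauchy's estimate on $m_j'$. The sum over $j$ of these errors is $O(\underline y^{-b})$.

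Let $W:=\zeta_0^\alpha-\overline{\zeta_0^{\alpha'}}$, so that $\zeta-\overline{\zeta'}=W-2\I\eta j$. By \eqref{eta} we have $2\pi|\tau|^2=2\eta$. Comparing the sum with an integral,
$$
\Re\sum_{j<k_{\alpha'}}\frac{2\I\eta}{W-2\I\eta j}=\log\Big|\frac{W}{W-2\I\eta k_{\alpha'}}\Big|+O(\underline y^{-1}).
$$
The quotient on the right is exactly the one in \eqref{green}. Hence, on $\G$,
$$
\sum_j\E[D_j^2|\F_j]=V_\ell+O(A^2\underline y^{-b}).
$$

The conditional variance thus converges in probability to the constant $V$, and the Lindeberg condition holds. The martingale central limit theorem \cite[Corollary 3.1]{HH} gives $\sum_jD_j\Longrightarrow\Norm(0,V)$.
\end{proof}

\section{Proof of the limit theorems}\label{sec:final}
\subsection{From the real line to the upper half-plane}
Let $\mu=f\,dx\,\nu(dt)$ be a test measure, and let $y:=\ell^{1/4}$. We cut the plane into cells, each of which is the product of an interval of length $\ell^{-3}$ and a set $\{t:\lfloor\ell t\rfloor=k\}$. To each cell that meets the support of $f$, with left endpoint $x$ and $\mu$-mass $c$, we associate the two triples
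$$
(\ell x+\I y,\ k,\ 2c)\qquad\text{and}\qquad(\ell x+2\I y,\ k,\ -c).
$$
This defines a family $(z_\alpha,k_\alpha,c_\alpha)$ with $O(\ell^4)$ members. It satisfies $\sum|c_\alpha|\lesssim1$, $\sum c_\alpha=\mu(\R^2)$ and $\sum y_\alpha^{-20}\to0$.

\begin{lem}[Lifting a test measure]\label{lem:lift}
Let $u_k$ be harmonic functions on the upper half-plane, with boundary values almost everywhere. Assume that $|u_k(z)|\le C_A\ell$ whenever $|z|,|k|\le A\ell$, for every $A$. Then
\begin{equation}\label{lift}
\int u_{\lfloor\ell t\rfloor}(\ell x)\,\mu(dx,dt)=\sum_\alpha c_\alpha u_{k_\alpha}(z_\alpha)+O(\ell^{-1/2}).
\end{equation}
Moreover, let $\Omega_\alpha:=\Omega(x_\alpha,k_\alpha)$, and order each pair so that $k_\alpha\ge k_{\alpha'}$. Then
\begin{equation}\label{energy}
\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}\log\frac{|\Omega_\alpha-\Omega_{\alpha'}+\I(y_\alpha+y_{\alpha'})|}{\ell}
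\longrightarrow\iint\log|\Omega(P)-\Omega(P')|\,\mu(dP)\mu(dP').
\end{equation}
\end{lem}
\begin{proof}
Let $\psi(v):=\int u_{\lfloor\ell t\rfloor}(\ell x+\I v)\,\mu(dx,dt)$ for $0\le v\le2y$. This function is continuous at $0$ by dominated convergence. By harmonicity and two integrations by parts,
$$
\psi''(v)=-\ell^{-2}\iint u_{\lfloor\ell t\rfloor}(\ell x+\I v)\,\partial_x^2f\,dx\,\nu(dt)=O(\ell^{-1}).
$$
Hence $\psi(0)=2\psi(y)-\psi(2y)+O(y^2/\ell)$. At heights $y$ and $2y$ we have $|\nabla u_k|\lesssim\ell/y$. Replacing $x$ by the left endpoint of its cell therefore costs $O(\ell^{-1})$, and \eqref{lift} follows.

In \eqref{energy}, undoing this replacement costs $O(\ell^{-2}/y)$. We obtain four integrals against $\mu\otimes\mu$, one for each choice of heights, with coefficients $4,-2,-2,1$. Each integrand converges to $\log|\Omega(P)-\Omega(P')|$ for $P\ne P'$, that is, almost everywhere. It is bounded in absolute value by $C+|\log|x-x'+s||$, where $s$ is bounded and depends only on $t,t',\ell$. Since $f$ is bounded, the integrands are uniformly integrable, and \eqref{energy} follows.
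\end{proof}

\subsection{Proof of Theorem \ref{theo:dirichlet}}
We apply \eqref{lift} to $u_k=Y(\cdot,k)$, whose boundary values are $Y_k$. The bound $|u_k|\lesssim\ell$ follows from $|h_k-h_0|\le k$ and \eqref{discrepancy}.

The support of $\mu$ is a compact subset of $\{t>0\}$, so the $k_\alpha$ are of order $\ell$ and Proposition \ref{prop:clt} applies. It remains to find the limit of $V_\ell$. We divide the numerator and the denominator in \eqref{green} by $\ell$. The numerator converges uniformly to $|\Omega(P)-\overline{\Omega(P')}|$, which stays away from $0$. The denominator is handled by \eqref{energy}. This gives the variance in the statement.\qed

\subsection{Restarting a stationary chain}
Consider a stationary chain, and let $L:=\lceil\ell^2\rceil$. We condition on $\C_{-L}$ and use it as the initial configuration. By stationarity, $\P(\C_{-L}\notin\X(K))$ does not depend on $\ell$ and tends to $0$ as $K\to\infty$. Since Proposition \ref{prop:clt} is uniform over $\X(K)$, we may assume that $\C_{-L}\in\X(K)$ with $K$ fixed.

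Let $(z_\alpha,k_\alpha,c_\alpha)$ be a family such that
$$
|z_\alpha|,|k_\alpha|\lesssim\ell,\qquad \sum|c_\alpha|\lesssim1,\qquad \sum c_\alpha=0,\qquad \sum y_\alpha^{-p}\to0 .
$$
The points $z_\alpha+(L+k_\alpha)\tau$ lie in a disc of radius $O(\ell)$, whose height and distance to the origin are both of order $L$. By \eqref{discrepancy}, the oscillation of $h_{-L}$ on this disc is $O(\ell L^{\gamma-1})=O(\ell^{2\gamma-1})$. Since $\sum c_\alpha=0$, the contribution of $h_{-L}$ tends to $0$.

For the restarted chain, the numerator in \eqref{green} equals $2\eta L(1+O(\ell/L))$, and the constant $\log(2\eta L)$ also cancels in the sum. Proposition \ref{prop:clt} then yields the following statement. If, with pairs ordered as in Lemma \ref{lem:lift},
\begin{equation}\label{Vstat}
-\frac{\sigma^2}{2\pi^2}\sum_{\alpha,\alpha'}c_\alpha c_{\alpha'}\log|\Omega_\alpha-\Omega_{\alpha'}+\I(y_\alpha+y_{\alpha'})|\longrightarrow V,
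\end{equation}
then
\begin{equation}\label{cltstat}
\sum_\alpha c_\alpha h_{k_\alpha}(z_\alpha)\Longrightarrow\Norm(0,V)
\qquad\text{and}\qquad
\P\big(\max_\alpha|m_{k_\alpha}(z_\alpha)|\le1\big)\to1 .
\end{equation}

\subsection{Proof of Theorem \ref{theo:stationary}}
On the event $\{\C_0\in\X(K)\}$, the functions $u_k=h_k-H_0(0)$ satisfy the assumption of Lemma \ref{lem:lift}, by \eqref{eta} and \eqref{discrepancy}. The probability of this event tends to $1$ as $K\to\infty$. Since $\mu$ has mass zero, \eqref{lift} shows that
$$
\int H_{\lfloor\ell t\rfloor}(\ell x)\,\mu(dx,dt)-\sum_\alpha c_\alpha h_{k_\alpha}(z_\alpha)\longrightarrow0\quad\text{in probability.}
$$
Since $\sum c_\alpha=0$, the factor $\ell$ in \eqref{energy} plays no role. Hence \eqref{Vstat} holds with the variance in the statement, and \eqref{cltstat} concludes the proof.\qed

\subsection{Proof of Theorem \ref{theo:points}}
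We take $y:=(\log\ell)^{1/4}$, $z_\alpha:=x_\alpha+\I y$, and the coefficients $c_\alpha/\sqrt{\log\ell}$. For $k_\alpha\ge k_{\alpha'}$ we have $\Im(\Omega_\alpha-\Omega_{\alpha'})\ge0$, so that
$$
\log|\Omega_\alpha-\Omega_{\alpha'}+2\I y|=\log(2+|\Omega_\alpha-\Omega_{\alpha'}|)+O(\log\log\ell).
$$
Thus \eqref{Vstat} holds with the variance in the statement. By \eqref{boundary} and the second part of \eqref{cltstat}, with probability tending to $1$ we have
$$
|H_{k_\alpha}(x_\alpha)-h_{k_\alpha}(z_\alpha)|\lesssim y=o(\sqrt{\log\ell}).
$$
The first claim follows from \eqref{cltstat}.

For the tagged bead, fix $s\in\R$ and let $x:=k\theta/\pi+s\sqrt{\log k}$. Then
$$
\{\lambda_k\le x\}=\{N_k(x)\ge N_0(0)\}=\big\{H_k(x)-H_0(0)\ge-s\sqrt{\log k}\big\}.
$$
We apply the first claim with $\ell=k$, the points $(x,k)$ and $(0,0)$, and the coefficients $1$ and $-1$. Here $a_{12}=1$ and $a_{11}=a_{22}=0$, so the limiting variance is $\sigma^2/\pi^2$.\qed

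\section{Auxiliary proofs}\label{sec:aux}
\subsection{Proof of Lemma \ref{lem:apriori}}
We have $|H(s)-H(0)|\le K(1+|s|)^\gamma$. The holomorphic function
$$
\Phi(z):=\int H(s)\Big(\frac1{s-z}-\frac s{1+s^2}\Big)ds
$$
is therefore well defined, and its imaginary part is $\pi h$. Integrating by parts,
$$
\Phi'(z)=\int\frac{H(s)-H(0)}{(s-z)^2}\,ds=\lim_{R\to\infty}\int_{[-R,R]}\frac{\C(ds)-ds}{s-z}=m(z).
$$
Any other holomorphic function with the same imaginary part differs from $\Phi$ by a constant. Both terms on the left of \eqref{discrepancy} are at most
$$
Ky\int\frac{(1+|s|)^\gamma}{|s-z|^2}\,ds\lesssim K(1+|z|)^\gamma .
$$
Identity \eqref{ward} is the imaginary part of the definition of $m$.

By right-continuity, it suffices to prove \eqref{boundary} for $x\notin\C$. We have $\pi\partial_vh(x+\I v)=\Re m(x+\I v)$. Writing $d=\lambda-x$, we get
$$
\pi\big(h(z)-H(x)\big)-y\Re m(z)=\sum_{\lambda\in\C}\Big(\arctan\frac yd-\frac{yd}{d^2+y^2}\Big).
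$$
Each term is $O(1)$ for $|d|\le y$ and $O(y^3/|d|^3)$ for $|d|\ge y$. In both cases it is $O(y^2|\lambda-z|^{-2})$, and \eqref{boundary} follows from \eqref{ward}.\qed

\subsection{Proof of Proposition \ref{prop:existence}}
\textbf{The $\beta$-bead process.} Take a grid of mesh $2^{n\gamma}$ in $[-2^n,2^n]$. By (b) and Chebyshev's inequality, the probability that $|N(x)-N(0)-x|>2^{n\gamma}$ at some point of the grid is at most $C_\beta'\,n2^{n(1-3\gamma)}$. This is summable for $\gamma>1/3$. The Borel--Cantelli lemma and the monotonicity of $N$ show that $\sineb$ belongs to $\X$ almost surely.

\textbf{Tightness for general weights.} We start the chain from $\C_0=\Z$. Then
$$
m_0(z)=-\pi\cot(\pi z)-\I\pi=O(e^{-2\pi\Im z})\qquad\text{for }\Im z\ge1,
$$
so \eqref{initial} holds at all large heights, for every $b\in(1/2,1)$. We take $b=1-\gamma$.

Let $R=|x|$ be large. Consider the polygonal path through $\I R^\gamma$, $\I R$, $x+\I R$ and $x+\I R^\gamma$. It is covered by $O(\log R)$ discs $B(\zeta,\frac12\Im\zeta)$ with $\Im\zeta\ge R^\gamma$. By Proposition \ref{prop:linear}, outside an event of probability $O(R^{-2})$ we have $|m_k(z)|\lesssim(\Im z)^{\gamma-1}$ along the path. Integrating $\nabla h_k$ along the path and using \eqref{boundary} at both ends, we get
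$$
|H_k(x)-H_k(0)|\lesssim R^\gamma .
$$
We sum the exceptional probabilities over large integers $x$ and use the monotonicity of $N_k$. This gives
\begin{equation}\label{tight}
\lim_{K\to\infty}\ \sup_k\ \P(\C_k\notin\X(K))=0 .
\end{equation}

\textbf{Continuity of the transition.} Each set $\X(K)$ is compact for the vague topology. Let $\C^n\to\C$ in $\X(K)$. We label the points in increasing order so that $\lambda_j^n\to\lambda_j$ for every $j$, and we use the same weights for all $n$. The tails of the series defining $m$ are uniformly small by the discrepancy bound, and those of the series defining $\xi$ are uniformly small in $L^2$. Hence $F^n\to F$ in probability, locally uniformly in the upper half-plane.

The Poisson extensions $\pi^{-1}\arg F^n$ of the functions $\mathbf 1_{\{F^n<0\}}$ then converge, so these functions converge weakly to $\mathbf 1_{\{F<0\}}$. By \eqref{step}, $(\C^n)'\to\C'$ vaguely in probability.

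The transition kernel is thus continuous on each $\X(K)$. Together with \eqref{tight}, this shows that the Ces\`aro averages of the laws of $\C_k$ have a limit point, and that any limit point is an invariant law carried by $\X$.

\textbf{Absence of multiple points.} Let $n_r(\C)$ be the number of points of multiplicity at least $r$ in a fixed bounded interval. The step \eqref{step} lowers every multiplicity by one and adds simple points at new locations. For $r\ge2$ we therefore have
$$
n_r(\C')=n_{r+1}(\C)\le n_r(\C).
$$
Under an invariant law, the two extreme terms are finite and have the same distribution, so they are almost surely equal. Hence no point has multiplicity exactly $r$, for any $r\ge2$.\qed

\end{document}
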